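\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\opt}{OPT}
\DeclareMathOperator{\ctr}{ctr}
\DeclareMathOperator{\out}{Out}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\newcommand{\mwc}{\textsc{Multiway Cut}}
\newcommand{\ul}{\textsc{Uniform Labeling}}
\newcommand{\ml}{$M$-\textsc{Labeling}}
\newcommand{\problemdef}[3]{\begin{quote}\textsc{#1}\\ \textbf{Input:} #2\\ \textbf{Task:} #3\end{quote}}

\title{Subexponential-Time Algorithms for\\ Multiway Cut and Metric Labeling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\mwc{} asks for a smallest set of edges whose removal separates given terminals from each other. Subset convolution solves it in $O^*(2^n)$ time on $n$-vertex graphs, and it has been open whether the base~$2$ can be lowered (Inamdar et al., ITCS~2024). We show that on simple unweighted graphs, with any number of terminals, the problem can be solved deterministically in $2^{o(n)}$ time. Our algorithm builds on the recent subexponential algorithms for sparse constraint satisfaction, which by themselves cover neither dense graphs nor many terminals. We also prove a sparsification lemma for labeling problems on dense graphs. It gives $2^{o(n)}$-time algorithms for \textsc{Metric Labeling} with any fixed metric and arbitrary assignment costs, and for \textsc{Multicut} with a fixed number of pairs. Every symmetric cost matrix not covered by the lemma encodes \textsc{Max Cut} with a linear number of vertices.
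\end{abstract}

\section{Introduction}

Many cut problems ask for a partition of the vertices of a graph whose cost is a sum over the parts. Fast subset convolution solves them in $O^*(2^n)$ time~\cite{BHKK07}, and going below this bound has been difficult. Lokshtanov et al.~\cite{LSS23} did so for \textsc{Min $k$-Cut}, with a running time of $O((2-\varepsilon)^n)$ for some $\varepsilon>10^{-50}$. Inamdar et al.~\cite{IKPRS24} pointed out that nothing better than $O^*(2^n)$ is known for other basic problems, among them \mwc{} and \textsc{Multicut}, and designed $(1+\varepsilon)$-approximations with a base below~$2$. This leaves the following question.
\begin{quote}
Can \mwc{} be solved exactly in $O((2-\delta)^n)$ time for some $\delta>0$, regardless of the number of terminals?
\end{quote}

The recent $2^{o(n)}$-time algorithms for 3-SAT~\cite{Ant26,Ope26} do not answer it. In the general form given by Gaspers~\cite{Gas26}, they run in subexponential time if the constraints read $o(n\sqrt{\log n})$ bits in total and no constraint is too wide. The natural formulation of \mwc{} misses this bound for two reasons. First, the graph may have $\Theta(n^2)$ edges. The sparsification lemma for SAT~\cite{IPZ01} does not apply, since edges contribute costs and are not hard constraints. Second, the name of a terminal can take $\Theta(\log n)$ bits, which is too much even in a graph of bounded degree.

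We overcome both obstacles and answer the question, for simple unweighted graphs, with a subexponential running time. We then show that the first obstacle can be removed for a much wider class of problems if the number of parts is fixed. Table~\ref{tab:results} lists the results.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
problem & setting & running time\\\hline
\mwc & any number of terminals & $2^{O(n(\log\log n)^2/(\log n)^{1/4})}$\\
\textsc{Metric Labeling} & fixed metric & $O^*\big(2^{O(n\log\log n/(\log n)^{1/20})}\big)$\\
\textsc{Multicut} & fixed number of pairs & $2^{O(n\log\log n/(\log n)^{1/20})}$
\end{tabular}
\caption{Our results. All algorithms are exact and deterministic. The input graph is simple and unweighted and may have any density.}
\label{tab:results}
\end{table}

\paragraph*{Problem Definitions and Related Work.}
Our main problem is the following.

\problemdef{Multiway Cut}{A graph $G=(V,E)$ and a set $T\subseteq V$ of terminals.}{Find a smallest set of edges whose removal leaves no two terminals in the same connected component.}

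It is NP-hard already for three terminals~\cite{DJPSY94}, and it can be solved in $O^*(1.84^{\opt})$ time~\cite{CCF14}, where the optimum $\opt$ can be quadratic in~$n$. In \textsc{Multicut}, only specified pairs of terminals have to be separated. Algorithms faster than $2^n$ are known for variants that delete vertices~\cite{LSS14,Xia26}. For the edge version of \mwc{} with an unrestricted number of terminals, we know of no earlier algorithm with a base below~$2$.

We treat cut problems as labeling problems. Let $M$ be a symmetric integer matrix whose rows and columns are indexed by a set $T$ of labels.

\problemdef{$M$-Labeling}{A graph $G=(V,E)$ and assignment costs $c\colon V\times T\to\mathbb Z$.}{Find a labeling $x\colon V\to T$ minimizing $\sum_{v\in V}c(v,x_v)+\sum_{uv\in E}M(x_u,x_v)$.}

If $M$ is a metric, this is the \textsc{Metric Labeling} problem of Kleinberg and Tardos~\cite{KT02} with unit edge weights. In \ul{}, the set $T$ is part of the input, and an edge costs $1$ if it is \emph{cut}, that is, if its endpoints have different labels, and $0$ otherwise.

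The new SAT algorithms have been combined with problem-specific sparsification for, among others, \textsc{Set Cover} with small sets and \textsc{Hamiltonicity}~\cite{KKN26,CMZ26}. The work closest to ours in technique is Tandon's algorithm for counting linear extensions~\cite{Tan26}. It handles comparisons between variables with large domains, provided that the unary weights are piecewise polynomial with few pieces. Our assignment costs have no such structure, but we borrow two of its devices. One is a telescoping expansion of equality tests, and the other is the transmission of small connected sets along a centroid decomposition~\cite[Sections 3.2 and 4]{Tan26}. We prove the versions that we need.

\paragraph*{Overview.}
An optimal multiway cut contains at most $n$ edges between non-terminals. Using this, we contract edges until the graph on the non-terminals is sparse. The terminal edges remain as an arbitrary table of assignment costs. We then cover the solution by small connected tiles, each of which has one label. A tile with fewer than $\log n$ vertices can be given its cheapest label, and a larger tile can spread the cost of naming its label over its vertices. Hence only $2^{O(n\log\log n)}$ labelings matter. This is few enough to compare the labels of adjacent vertices with short approximate tests and to remove the error by rounding.

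For a fixed number of labels, the optimum may cut $\Theta(n^2)$ edges, and we sparsify differently. From a small sample of an optimal labeling, we compute a nearly optimal fractional labeling that is spread over as many labels as possible. It puts noticeable mass on the correct label of almost every vertex. If many edges still joined undecided vertices, then shifting mass at all of these vertices together would beat the optimum.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:many} treats many labels, and Section~\ref{sec:few} treats a fixed number of labels. Section~\ref{sec:hard} explains the restrictions in our results, and Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}
\label{sec:prelim}

Logarithms are binary, $[q]=\{1,\dots,q\}$, and $\ind{\cdot}$ is the indicator of a statement. The $O^*$-notation suppresses factors polynomial in the input size. We assume that $n$ exceeds a suitable constant. Input graphs are simple. The graphs constructed in Section~\ref{sec:many} may have parallel edges, but no loops.

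To \emph{fix} a vertex $v$ to a label $t$, we delete $v$, record the cost $c(v,t)$, and add $M(\cdot,t)$ to $c(u,\cdot)$ for each edge $uv$. We often \emph{guess} information about an optimal labeling. This means that we try all possibilities and discard the branches that violate the stated bounds. Each branch only restricts the set of labelings, so the best solution over all branches is optimal.

A \emph{Ring CSP} over a commutative ring consists of variables with finite domains and of constraints. Each constraint is a function from the assignments of a set of variables, its \emph{scope}, to the ring. Its \emph{width} is the logarithm of the number of assignments of its scope. The \emph{partition function} is the sum, over all assignments of the variables, of the product of the values of all constraints. The following result generalizes the algorithms of~\cite{Ant26,Ope26}.

\begin{theorem}[Gaspers {\cite[Theorem 27]{Gas26}}]
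\label{thm:csp}
Consider a Ring CSP whose constraint widths are at most $B$ and sum to at most $L$. Apart from reading the input, its partition function can be computed deterministically with $2^{O(L/\sqrt{\log(2+L/B)})}$ operations. Ring operations and evaluations of constraints count as single operations.
\end{theorem}

All partition functions below are polynomials in $\mathbb Z[y]$ whose degrees and coefficient lengths are polynomial in~$n$. We compute them in $\mathbb Z[y]/(2^\mu,y^\mu)$ for a sufficiently large $\mu=n^{O(1)}$. This determines them exactly, and each ring operation takes polynomial time.

\section{Problems with Many Labels}
\label{sec:many}

We first derive a form of Theorem~\ref{thm:csp} that charges only for the connections that a solution uses. Let $\Gamma$ be a loopless multigraph with at most $n$ nodes. We call its edges \emph{links}, and each link has a positive integer \emph{size}. For a set $F$ of links, $\|F\|$ is its total size and $F_v$ is the set of its links incident with~$v$.

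\begin{lemma}
\label{lem:links}
Let $1\le\Lambda,\beta\le(\log n)^{O(1)}$ and $n\le S\le n^2$. Suppose that all links have size at most $\beta$ and that, for every $j$, each node is incident with at most $\Lambda^j$ links of size $j$. For each node $v$, let $g_v$ be a ring-valued function on sets of links incident with $v$ that vanishes on sets of total size greater than $\beta$. Then
\[
\sum_{F:\ \|F\|\le S}\ \prod_v g_v(F_v)
\]
can be computed with $2^{O(S\log\log n/\sqrt{\log n})}$ operations and evaluations of the functions $g_v$.
\end{lemma}

\begin{proof}
Let $U$ be a set of nodes, and consider the links with an endpoint in $U$. The number of sets of such links with total size at most $s$ is at most
\begin{equation}
\label{eq:count}
(2\Lambda)^s\prod_{f}\big(1+(2\Lambda)^{-\mathrm{size}(f)}\big)
\le(2\Lambda)^s\exp\Big(|U|\sum_{j\ge1}2^{-j}\Big)=(2\Lambda)^s e^{|U|},
\end{equation}
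where $f$ ranges over these links.

Partition the nodes into groups $V_1,\dots,V_K$ of size $O(n^{2/3})$, where $K=\lceil n^{1/3}\rceil$. The \emph{profile} of $F$ records for all $i\le j$ the total size $s_{ij}=s_{ji}$ of its links between $V_i$ and $V_j$. There are at most $(S+1)^{K^2}$ profiles of total size at most $S$, and we handle them separately. A profile contributes zero unless $\sum_j s_{ij}\le\beta|V_i|$ for all $i$.

For each remaining profile, we build a Ring CSP. The variable $X_{ij}=X_{ji}$ ranges over the sets of links between $V_i$ and $V_j$ of total size exactly $s_{ij}$. If some domain is empty, we skip the profile. Constraint $i$ has scope $X_{i1},\dots,X_{iK}$ and value $\prod_{v\in V_i}g_v(F_v)$, where $F$ is the union of the chosen sets. The partition function is the contribution of the profile.

By~\eqref{eq:count} with $U=V_i$, each constraint has width at most $B=n^{2/3}(\log n)^{O(1)}$. By~\eqref{eq:count} for the set of all nodes, the product of all domain sizes is at most $(2\Lambda)^Se^n$. Each variable is in at most two scopes, so the widths sum to at most some $L=\Theta(S\log\log n)$. Since $\log(2+L/B)=\Omega(\log n)$, Theorem~\ref{thm:csp} gives the claimed bound for one profile. The number of profiles and the work for listing domains and constraint tables are at most $2^{n^{2/3}(\log n)^{O(1)}}$, which the bound absorbs.
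\end{proof}

\subsection{Uniform Labeling}

We next solve \ul{} on sparse graphs with arbitrary assignment costs.

\begin{proposition}
\label{prop:sparse}
Let $n\log\log n\le m\le n\log n$. An instance of \ul{} with at most $n$ vertices, at most $n$ labels, at most $m$ edges, and nonnegative assignment costs bounded by $n^{O(1)}$ can be solved in $2^{O(m(\log\log n)^2/\sqrt{\log n})}$ time.
\end{proposition}

\begin{proof}
It suffices to compute the optimal cost, since a labeling can then be found by fixing one vertex at a time. Let $\ell=\lceil\log n\rceil$ and $\Delta=\ell^3$. At most $2n/\log^2n$ vertices have degree greater than $\Delta$. We guess their labels and fix them, which gives $2^{O(n/\log n)}$ branches. Let $(V,E)$ be the remaining graph, with an arbitrary order on~$V$. Each vertex lies in at most $\Delta^{2j}$ connected sets of size $j$, because each such set is the vertex set of a walk of length $2(j-1)$ starting at that vertex.

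For every nonempty connected set $P$, fix a spanning tree and a centroid $\ctr(P)$ of that tree by some deterministic rule. The \emph{children} of $P$ are the vertex sets of the components of the tree after deleting $\ctr(P)$. There are at most $\Delta$ children. Each is connected, contains a neighbor of $\ctr(P)$, and has size at most $|P|/2$.

\smallskip\noindent\emph{Step 1: Tilings.}
Write $c(P,t)=\sum_{v\in P}c(v,t)$. A \emph{tile} is a nonempty connected set of size at most $\Delta\ell$. If $|P|\ge\ell$, then every label is \emph{allowed} for the tile $P$. Otherwise, only the first label $t$ minimizing $c(P,t)$ is allowed. A \emph{tiling} is a partition of $V$ into tiles, together with an allowed label for each tile. It defines a labeling $x$ of $V$.

Some tiling defines an optimal labeling. To see this, take an optimal labeling and consider the components formed by its uncut edges. Give each component with fewer than $\ell$ vertices its allowed label. This does not increase the cost, as all edges leaving the component were already cut. The other components keep their labels. A connected set with more than $\Delta\ell$ vertices has a child of size at least $\ell$, and the rest of the set is also connected and of size at least $\ell$. By repeatedly splitting off such a child, we partition each of these other components into tiles of size at least~$\ell$.

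There are at most $(2\Delta)^{2n}$ tilings. Indeed, list the tiles in the order of their smallest vertices. There are at most $2^n$ sequences of sizes. A tile of size $j$ contains the smallest vertex not yet covered, so there are at most $\Delta^{2j}$ choices for it. It has at most $2^j$ allowed labels because $n\le 2^\ell$.

With $c(x)=\sum_v c(v,x_v)$, define
\[
Z=\sum_{\text{tilings}}y^{c(x)}\prod_{uv\in E}\big(y+\ind{x_u=x_v}\big).
\]
Each summand has nonnegative coefficients, and its lowest exponent is the cost of $x$. Hence the lowest exponent in $Z$ is the optimal cost.

\smallskip\noindent\emph{Step 2: Tests.}
Choose a prime $p$ with $4\ell\le p\le8\ell$, and assign to the labels $t$ distinct polynomials $f_t$ over $\mathbb F_p$ of degree less than $\ell$. For $0\le\rho\le\ell$, let $a_\rho(t,t')$ be the probability that $f_t$ and $f_{t'}$ agree on a uniformly random $\rho$-element subset of $\mathbb F_p$. If $t=t'$, then $a_\rho=1$. Otherwise, the polynomials agree on fewer than $\ell$ points, so $a_\rho\le4^{-\rho}$ and $a_\ell=0$. Put $d_0=y+1$ and $d_\rho=a_\rho-a_{\rho-1}$ for $\rho\ge1$. Then $\sum_\rho d_\rho(t,t')=y+\ind{t=t'}$, and therefore
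\begin{equation}
\label{eq:expand}
Z=\sum_{\text{tilings}}\ \sum_{\boldsymbol\rho\in\{0,\dots,\ell\}^E}y^{c(x)}\prod_{e=uv\in E}d_{\rho_e}(x_u,x_v).
\end{equation}
The absolute values of the coefficients of $d_\rho$ sum to at most $4^{1-\rho}$. Let $|\boldsymbol\rho|=\sum_e\rho_e$ and $R=\lceil2n\log(2\Delta)+3m\rceil+2=O(m)$. Omitting any collection of terms with $|\boldsymbol\rho|>R$ from~\eqref{eq:expand} changes each coefficient by at most
\begin{equation}
\label{eq:error}
(2\Delta)^{2n}\,4^m\sum_{|\boldsymbol\rho|>R}4^{-|\boldsymbol\rho|}
\le(2\Delta)^{2n}\,4^m\,2^{-R}\sum_{\boldsymbol\rho}2^{-|\boldsymbol\rho|}
\le(2\Delta)^{2n}\,8^m\,2^{-R}\le\tfrac14 .
\end{equation}

A \emph{test} consists of a \emph{grade} $\rho\in\{0,\dots,\ell\}$ and a function $A\to\mathbb F_p$, where $A\subseteq\mathbb F_p$ has size $\rho$ or $\rho-1$. A label $t$ \emph{passes} the test if $f_t$ extends this function. The only test of grade $0$ has weight $p!\,(y+1)$. A test of grade $\rho\ge1$ has the integer weight $p!/\binom p\rho$ if $|A|=\rho$, and $-p!/\binom p{\rho-1}$ otherwise. There are at most $(2p^2)^\rho$ tests of grade $\rho$. The weights of those passed by both $t$ and $t'$ sum to $p!\,d_\rho(t,t')$.

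\smallskip\noindent\emph{Step 3: Links.}
Let $E(P)$ be the set of edges with at least one endpoint in $P$. A \emph{token} is a pair $(P,\tau)$, where $P$ is a tile and $\tau$ assigns a test $\tau_e$ to each $e\in E(P)$. Its size is $|P|$ plus the sum of the grades of these tests. Its children are the tokens $(P',\tau|_{E(P')})$ for the children $P'$ of $P$. We build a multigraph $\Gamma$ on $V$ with two kinds of links.
\begin{itemize}
\item For each edge $e$ and each test, an \emph{edge link} carrying $e$ and that test joins the endpoints of $e$. Its size is one plus the grade of the test.
\item For each token $(P,\tau)$ and each vertex $u\notin P$ with a neighbor in $P$, a \emph{token link} carrying $(P,\tau)$ leads from $u$ to $\ctr(P)$. Its size is that of the token.
\end{itemize}
Each node $v$ is incident with $\ell^{O(j)}$ links of size $j$. This is clear for edge links. For a token link, $P\cup\{u\}$ is a connected set of size at most $j+1$ containing $v$, which gives $\ell^{O(j)}$ choices for $P$ and $u$. There are at most $\binom{\Delta j+j}{j}\le(e(\Delta+1))^j$ choices for the grades, and then at most $(2p^2)^j$ choices for the tests.

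For a token $(P,\tau)$ with $\ctr(P)=v$, let $\out(P,\tau)$ consist of the edge links carrying $(e,\tau_e)$ for the edges $e$ at $v$ and the token links from $v$ carrying the children of $(P,\tau)$. Given $v$, this set determines the token. Let $w_v$ be the product of the weights of $\tau_e$ over the edges $e$ whose smaller endpoint is $v$. We define $g_v$ as follows.
\begin{enumerate}
\item If $F_v=\out(P,\tau)$ for such a token, we call $v$ a \emph{root} and set $g_v(F_v)=w_v\sum_t y^{c(P,t)}$. The sum is over the labels that are allowed for $P$ and pass all tests in $\tau$.
\item If $F_v$ consists of $\out(P,\tau)$ and one link into $v$ carrying $(P,\tau)$, we set $g_v(F_v)=w_v$.
\item Otherwise, $g_v(F_v)=0$.
\end{enumerate}
In the first two cases, we say that $v$ \emph{holds} $(P,\tau)$, and we have $\|F_v\|\le\ell^{O(1)}$. All links have size $\ell^{O(1)}$ as well. We call $F$ \emph{valid} if every vertex holds a token.

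We claim that valid sets correspond bijectively to pairs consisting of a partition of $V$ into tiles and an assignment $\tau$ of tests to all edges. Given such a pair, decompose each tile recursively into its children. Every vertex $v$ is the centroid of exactly one resulting set $P_v$, and $F=\bigcup_v\out(P_v,\tau|_{E(P_v)})$ is valid.

Conversely, let $F$ be valid and let $v$ hold $(P_v,\tau^v)$. Each non-root has exactly one incoming token link, and we call the start of this link its parent. The tokens held by the vertices with parent $u$ are exactly the children of the token of $u$. Sets grow strictly from a vertex to its parent, so the parent relation is a forest. By induction on $|P_u|$, the descendants of $u$, including $u$, are exactly the vertices in $P_u$. Thus, the sets of the roots partition $V$. Each edge $e$ has exactly one edge link in $F$, which defines a test $\tau_e$, and the same induction gives $\tau^u=\tau|_{E(P_u)}$. So $F$ arises from exactly one pair, and the claim follows.

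\smallskip\noindent\emph{Step 4: Evaluation.}
Fix a partition into tiles and a vector $\boldsymbol\rho$ of grades. For a corresponding valid set $F$, the product $\prod_vg_v(F_v)$ equals the product of all test weights times $\sum y^{c(x)}$. Here the sum is over the tilings with this partition in which both endpoints of each edge pass its test. Summing over all tests with grades $\boldsymbol\rho$ therefore gives $(p!)^{|E|}$ times the terms of~\eqref{eq:expand} that have this partition and these grades.

The size $\|F\|$ depends only on the partition and on $\boldsymbol\rho$. Each vertex lies in at most $h=1+\lceil\log(\Delta\ell)\rceil$ of the sets $P_v$, and so each edge lies in at most $2h$ of the sets $E(P_v)$. Hence $\|F\|\le m+|\boldsymbol\rho|+h(n+2|\boldsymbol\rho|)$. We apply Lemma~\ref{lem:links} with
\[
S=m+R+h(n+2R)=O(m\log\log n)
\]
and divide the result by $(p!)^{|E|}$. This yields~\eqref{eq:expand} except for some terms with $|\boldsymbol\rho|>R$. By~\eqref{eq:error}, rounding each coefficient to the nearest integer gives $Z$. The multigraph $\Gamma$ can be built in quasipolynomial time and each $g_v$ can be evaluated in polynomial time, so the running time is $2^{O(m(\log\log n)^2/\sqrt{\log n})}$.
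\end{proof}

\subsection{Multiway Cut}

Let $(G,T)$ be an instance of \mwc{} with $T\neq\emptyset$. Edges between terminals belong to every solution, and we remove them. For a non-terminal $v$, let $c(v,t)$ be the number of edges from $v$ to $T\setminus\{t\}$. Each labeling of $G-T$ gives a multiway cut whose size is its cost. Conversely, a multiway cut gives a labeling of no greater cost: label each component by its terminal, or by any one terminal if it contains none. It thus suffices to solve the instance $(G-T,c)$ of \ul.

\begin{lemma}
\label{lem:few}
Every optimal labeling of $(G-T,c)$ cuts at most $n$ edges of $G-T$.
\end{lemma}

\begin{proof}
Let $v$ have $k_v$ neighbors in $T$. Since $G$ is simple, $k_v-1\le c(v,t)\le k_v$ for all $t$. A constant labeling cuts no edge of $G-T$ and so costs at most $\sum_vk_v$. The assignment costs of any labeling sum to at least $\sum_vk_v-n$.
\end{proof}

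We use this bound to make the graph sparse. The procedure combines edge-disjoint forests, as in the sparse certificates of Nagamochi and Ibaraki~\cite{NI92}, with the contraction of edges that are unlikely to be cut, as in the algorithm of Karger and Stein~\cite{KS96}.

\begin{lemma}
\label{lem:contract}
For every integer $2\le D\le\log n$, the instance $(G-T,c)$ can be reduced in $2^{O(n\log D/D)}$ time to instances of \ul{} with at most $n$ vertices, the same labels, at most $3Dn$ edges, and assignment costs between $0$ and $n^2$.
\end{lemma}

\begin{proof}
Let $x^*$ be an optimal labeling and $s=\lceil n/\log^2n\rceil$. When we contract an edge, we add up the assignment costs of its endpoints, keep parallel edges, and delete loops. If $x^*$ does not cut the edge, this preserves $x^*$ and its cost.

Initially all edges are unmarked. In each round, we repeat the following $D$ times: compute a spanning forest of the unmarked edges, and select and mark $s$ of its edges. This gives $D$ edge-disjoint forests. We guess one of them with the fewest edges cut by $x^*$, guess which of its edges are cut, and contract its other edges. The process stops as soon as a spanning forest has fewer than $s$ edges. At that point, the unmarked edges have fewer than $2s$ endpoints. We guess the labels of these endpoints and fix them, after which only marked edges remain.

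Suppose that $r$ rounds are completed and that the forest guessed in round $i$ has $k_i$ cut edges. Round $i$ marks at least $Dk_i$ cut edges, and no edge is marked twice. Lemma~\ref{lem:few} hence gives $\sum_ik_i\le n/D$. Round $i$ also reduces the number of vertices by $s-k_i$, so $rs\le n+n/D\le2n$. At most $Ds(r+1)\le3Dn$ edges are marked. Each assignment cost counts distinct edges of $G$ and is thus at most $n^2$.

There are at most $D^{2n/s}$ choices for the forests and $n^{2s}=2^{O(n/\log n)}$ choices for the final labels. The cut edges in the guessed forests occupy at most $n/D$ out of $2n$ positions, which gives at most $(2eD)^{n/D}$ choices. Each branch takes polynomial time.
\end{proof}

\begin{theorem}
\label{thm:mwc}
\mwc{} on simple unweighted $n$-vertex graphs with any number of terminals can be solved deterministically in $2^{O(n(\log\log n)^2/(\log n)^{1/4})}$ time.
\end{theorem}

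\begin{proof}
Apply Lemma~\ref{lem:contract} with $D=\lceil(\log n)^{1/4}\rceil$, and solve each resulting instance by Proposition~\ref{prop:sparse} with $m=3Dn$. The logarithm of the running time is $O(n\log D/D+Dn(\log\log n)^2/\sqrt{\log n})$.
\end{proof}

\section{Problems with Few Labels}
\label{sec:few}

In this section, $M$ is a fixed symmetric integer matrix on the labels $[q]$, and hidden constants depend on $M$. We call $M$ \emph{attractive} if $M(a,a)+M(b,b)\le2M(a,b)$ for all $a,b$. Every metric is attractive. Let $\kappa$ be the largest absolute value of an entry. After subtracting constants, we have $\min_ac(v,a)=0$ for each $v$. No optimal labeling then uses an assignment cost above $2\kappa n$, so we can cap all assignment costs at $2\kappa n+1$.

We maintain a nonempty \emph{list} $L_v\subseteq[q]$ for each vertex. A labeling $x$ \emph{respects} the lists if $x_v\in L_v$ for all $v$. With $\mathbf e_a$ denoting the $a$-th unit vector, let
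\[
\delta(a,b,a',b')=(\mathbf e_a-\mathbf e_b)^\top M(\mathbf e_{a'}-\mathbf e_{b'}).
\]
So $M$ is attractive if and only if $\delta(a,b,a,b)\le0$ for all $a,b$. An edge $uv$ is \emph{active} if $\delta(a,b,a',b')\ne0$ for some $a,b\in L_u$ and $a',b'\in L_v$. If it is inactive, then for any fixed $b\in L_u$ and $b'\in L_v$,
\[
M(a,a')=M(a,b')+M(b,a')-M(b,b')\qquad\text{for all }a\in L_u,\ a'\in L_v .
\]
An inactive edge can therefore be \emph{absorbed} into the assignment costs of its endpoints. Shrinking the lists never activates an edge, and a vertex with a one-element list has no active edge. The next lemma halves the number of active edges at each vertex. Its first step follows the sampling method of Arora et al.~\cite{AKK99}.

\begin{lemma}
\label{lem:halve}
Let $M$ be attractive and $2\le D\le n$. Suppose that an optimal labeling $x^*$ respects the lists and that each vertex has at most $D$ active edges. After guessing $O(nD^{-1/9}\log D)$ bits, one can compute in polynomial time sublists that $x^*$ respects and for which each vertex has at most $D/2$ active edges.
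\end{lemma}

\begin{proof}
Absorb all inactive edges. The assignment costs remain $O(n)$ in absolute value. A \emph{fractional labeling} $z$ gives each vertex a probability vector $z_v\in\mathbb R^q$ supported on $L_v$. Let
\[
C(z)=\sum_{v,a}c(v,a)z_v(a),\qquad Q(z)=\sum_{uv\text{ active}}z_u^\top Mz_v,\qquad h_v(z)=\sum_{u:\ uv\text{ active}}z_u .
\]
Then $F(z)=C(z)+Q(z)$ is the expected cost when the labels are drawn independently according to $z$. Hence $F(z)\ge\opt$ for every fractional labeling $z$, with equality for the indicator vector $z^*$ of $x^*$.

\smallskip\noindent\emph{Step 1: A polytope of nearly optimal points.}
Let $r=\lceil D^{1/3}\rceil$, and include each vertex in a set $U$ independently with probability $1/r$. Let $\hat h_v$ be $r$ times the sum of $z^*_u$ over all $u\in U$ for which $uv$ is active. Each coordinate of $\hat h_v-h_v(z^*)$ has mean $0$ and variance at most $Dr$. By Markov's inequality, some set $U$ satisfies $|U|\le3n/r$ and
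\[
\sum_v\|\hat h_v-h_v(z^*)\|_1\le\eta,\qquad\text{where }\eta=\lceil3qn\sqrt{Dr}\,\rceil=O(nD^{2/3}).
\]
We guess such a set, the labels of its vertices under $x^*$, and the integer $C(z^*)$. Let $K$ be the polytope of fractional labelings $z$ with $C(z)\le C(z^*)$ and $\sum_v\|\hat h_v-h_v(z)\|_1\le\eta$. It contains $z^*$. Since $M$ is symmetric, every $z\in K$ satisfies
\begin{equation}
\label{eq:near}
F(z)-\opt\le Q(z)-Q(z^*)=\tfrac12\sum_v(z_v+z_v^*)^\top M\big(h_v(z)-h_v(z^*)\big)\le2\kappa\eta .
\end{equation}

\smallskip\noindent\emph{Step 2: New lists.}
Let $\theta=1/\lceil D^{1/9}\rceil$. By linear programming, we find a point $z\in K$ maximizing
\[
\Phi(z)=\sum_{v,a}\min\{z_v(a),2\theta\}.
\]
Put $L'_v=\{a: z_v(a)\ge\theta\}$, and call $v$ \emph{bad} if $x_v^*\notin L'_v$. To bound the number $k$ of bad vertices, consider $z'=(1-\theta)z+\theta z^*\in K$. Each term of $\Phi(z')$ is at least $1-\theta$ times the corresponding term of $\Phi(z)$. If $v$ is bad and $a=x_v^*$, then $z'_v(a)=(1-\theta)z_v(a)+\theta<2\theta$, so this term exceeds that bound by $\theta$. Thus $\Phi(z)\ge\Phi(z')\ge(1-\theta)\Phi(z)+\theta k$, which gives $k\le\Phi(z)\le2\theta qn$.

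\smallskip\noindent\emph{Step 3: Few edges stay active.}
Fix labels with $\delta(a,b,a',b')\ne0$, and choose $\sigma\in\{-1,1\}$ such that $\sigma\,\delta(a,b,a',b')\le-1$. Let $X=\{v: a,b\in L'_v\}$ and $Y=\{v: a',b'\in L'_v\}$. Let $e(X,Y)$ be the number of active edges with one endpoint in $X$ and the other in $Y$. Define
\[
w_v=\tfrac\theta2\big(\ind{v\in X}(\mathbf e_a-\mathbf e_b)+\sigma\,\ind{v\in Y}(\mathbf e_{a'}-\mathbf e_{b'})\big).
\]
The coordinates of $w_v$ sum to zero, have absolute value at most $\theta$, and vanish outside $L'_v$. So $z+w$ and $z-w$ are fractional labelings. When we expand $w_u^\top Mw_v$, the terms containing $\delta(a,b,a,b)$ or $\delta(a',b',a',b')$ are nonpositive because $M$ is attractive. Therefore
\[
w_u^\top Mw_v\le-\tfrac{\theta^2}{4}\big(\ind{u\in X,\,v\in Y}+\ind{u\in Y,\,v\in X}\big).
\]
Together with $F(z\pm w)\ge\opt$ and~\eqref{eq:near}, this yields
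\[
-4\kappa\eta\le F(z+w)+F(z-w)-2F(z)=2Q(w)\le-\tfrac{\theta^2}{2}\,e(X,Y).
\]
Hence $e(X,Y)\le8\kappa\eta/\theta^2=O(nD^{8/9})$. Every edge that is active for the sets $L'_v$ is counted by $e(X,Y)$ for one of at most $q^4$ choices of labels. So only $O(nD^{-1/9})$ vertices have more than $D/2$ such edges.

We guess these vertices and the bad ones, along with their labels under $x^*$, and give them one-element lists. Every other vertex $v$ gets the list $L'_v$. These lists have the required properties. In total, we guessed $O(\log n)$ bits for $C(z^*)$ and two labeled sets of $O(nD^{-1/9})$ vertices, which takes $O(nD^{-1/9}\log D)$ bits.
\end{proof}

Repeating this step gives the sparsification lemma. It does not depend on Theorem~\ref{thm:csp}.

\begin{proposition}
\label{prop:sparsify}
Let $M$ be attractive and $2\le D\le n$. In $O^*(2^{O(nD^{-1/9}\log D)})$ time, one can compute a family of list assignments such that each leaves at most $D$ active edges at every vertex and one of them is respected by an optimal labeling.
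\end{proposition}

\begin{proof}
Start with $L_v=[q]$ and apply Lemma~\ref{lem:halve} with the bounds $D'=n,n/2,n/4,\dots$ as long as $D'>D$. The numbers $n(D')^{-1/9}\log D'$ sum to $O(nD^{-1/9}\log D)$.
\end{proof}

\subsection{Metric Labeling and Multicut}

\begin{theorem}
\label{thm:metric}
For every fixed attractive matrix $M$, \ml{} on simple $n$-vertex graphs can be solved deterministically in $O^*(2^{O(n\log\log n/(\log n)^{1/20})})$ time. In particular, this bound holds for \textsc{Metric Labeling} with a fixed integer metric and for \textsc{Multicut} with a fixed number of pairs.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:sparsify} with $D=(\log n)^{9/20}$. For each list assignment, absorb the inactive edges and add constants to make all costs nonnegative. Form a Ring CSP with a variable $x_v\in L_v$ and a constraint $y^{c(v,x_v)}$ for each vertex, and a constraint $y^{M(x_u,x_v)}$ for each active edge. The lowest exponent in its partition function gives the least cost of a labeling that respects the lists. Such a labeling can be found by fixing one variable at a time. The widths are $O(1)$ and sum to $O(Dn)$, so Theorem~\ref{thm:csp} takes $2^{O(Dn/\sqrt{\log n})}$ time. The claimed bound follows from $D^{-1/9}=D/\sqrt{\log n}=(\log n)^{-1/20}$.

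For \textsc{Multicut}, try all partitions of the terminals that separate each specified pair. For each of them, introduce one label per part, fix the terminals accordingly, and use the metric $M(a,b)=\ind{a\ne b}$.
\end{proof}

\section{Harder Problems}
\label{sec:hard}

To our knowledge, neither \textsc{Max Cut} nor \textsc{Chromatic Number} has a $2^{o(n)}$-time algorithm on general graphs. We show that lifting any of three restrictions in our results would give one. The second reduction is in the spirit of the one by Dahlhaus et al.~\cite{DJPSY94}, but it uses a gadget for each vertex instead of each edge.

\begin{proposition}
\textsc{Max Cut} on $n$ vertices reduces in polynomial time to
\begin{enumerate}
\item[(i)] \ml{} on $2n$ vertices, for each fixed $M$ that is not attractive, and
\item[(ii)] \mwc{} on $4n+3$ vertices with three terminals and polynomially bounded edge weights.
\end{enumerate}
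Moreover, for $k\le n$, deciding $k$-colorability reduces to \textsc{Multicut} on $n+k$ vertices.
\end{proposition}

\begin{proof}
For (i), replace each vertex by two nonadjacent twins. Some maximum cut keeps all twins together, so this multiplies the maximum cut by four. It also makes all degrees even. Choose $a,b$ with $\delta(a,b,a,b)>0$. Set $c(v,t)=-\deg(v)M(t,t)/2$ for $t\in\{a,b\}$, and exclude the other labels by large costs. A labeling with $a$ and $b$ then costs $-\delta(a,b,a,b)/2$ times the number of cut edges.

For (ii), let the graph have $m$ edges and let $W=m+1$. Replace each vertex $v$ by a path $v_1v_2v_3v_4$ whose edges have weight $2W$. Use large assignment costs to restrict these four vertices to the lists $\{1,2\}$, $\{2,3\}$, $\{3,1\}$, and $\{1,2\}$. The lists at the ends of a path edge share one label, and we charge each end $W$ for taking it. Including these charges, the edge costs $2W$ if both ends or neither end takes the shared label, and $3W$ otherwise. So a path costs $6W$ for the labelings $(2,2,1,1)$ and $(1,3,3,2)$, and at least $7W$ for all others. For each original edge $uv$, add an edge $u_1v_4$ of weight one. If all paths cost $6W$, this edge is cut exactly when $u_1$ and $v_1$ have the same label. The optimum is thus $6Wn+m$ minus the maximum cut. Finally, add three terminals and join each vertex $u$ to terminal $t$ by an edge of weight $N-c(u,t)$, for a large polynomially bounded $N$. This realizes the assignment costs up to an additive constant.

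For the last claim, take the complete bipartite graph between the $n$ vertices and $k$ new vertices. The pairs to be separated are all pairs of new vertices and all edges of the original graph. Each original vertex can keep at most one edge, and all of them can keep one if and only if the original graph is $k$-colorable.
\end{proof}

\section{Conclusion}
\label{sec:concl}

We showed that \mwc{} on simple unweighted graphs can be solved in $2^{o(n)}$ time for any number of terminals. For a fixed symmetric matrix $M$, we showed that \ml{} is solvable in subexponential time if $M$ is attractive and encodes \textsc{Max Cut} otherwise.

Several questions remain. Theorem~\ref{thm:mwc} allows many labels and Theorem~\ref{thm:metric} allows arbitrary assignment costs, but on dense graphs we cannot handle both at once. It would also be interesting to bring the exponents down to the $n/\sqrt{\log n}$ of Theorem~\ref{thm:csp}. Finally, our algorithms do not cover general edge weights. Section~\ref{sec:hard} shows that a subexponential algorithm for that case would also solve \textsc{Max Cut} in subexponential time, but it leaves room for a smaller improvement.
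\begin{quote}
Can \mwc{} with polynomially bounded edge weights be solved in $O((2-\delta)^n)$ time for some $\delta>0$?
\end{quote}

\end{document}
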